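\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\overline{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\setminus}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\title{Nef divisors and small boundary strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

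\begin{abstract}
We prove that, in every positive characteristic, nefness on $\M_{0,n}$ cannot be tested on the boundary strata of bounded dimension, nor even on those of dimension at most a small multiple of $n^{1/12}$. We construct supermodular functions on the space of binary quadratic forms over a finite field, and show that the associated divisors are nef on all small strata but negative on an explicit rational curve. It follows that for infinitely many $n$ some divisor is ample on the whole boundary without being nef, and that F-curves can overestimate a nef threshold by a factor of order $n^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

Fulton suggested that the effective cycles on the moduli space $\M_{0,n}$ of stable pointed rational curves should be generated by boundary strata, as on a toric variety. For one-dimensional cycles this was examined by Keel and McKernan \cite{KM}, who confirmed it for $n\leq 7$ in characteristic zero. Faber \cite{Faber} considered the same problem for $\M_g$. Gibney, Keel and Morrison \cite{GKM} formulated it for all $\M_{g,n}$ and reduced it to genus zero, and it has since been known as the \textit{F-conjecture}.

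Let $K$ be an algebraically closed field. A \textit{stratum} of $\M_{0,n}$ over $K$ is the closure of the locus of curves with a given dual tree. The one-dimensional strata are called \textit{F-curves}. For an integer $d\geq 1$, consider the following statement:
\begin{quote}
$(\mathrm{F}_d)$\quad For every $n$, a divisor on $\M_{0,n}$ which is nef on all strata of dimension at most $d$ is nef.
\end{quote}
The F-conjecture is $(\mathrm{F}_1)$. Counterexamples to it in positive characteristic were found recently in \cite{Cx}, with the help of computer verifications. This leaves the question of whether the conjecture can be repaired by taking a larger $d$. A counterexample on a particular $\M_{0,n_0}$ does not decide this, because its pull-backs under forgetful maps already fail to be nef on a stratum of dimension $n_0-3$. Since strata are products of smaller moduli spaces, $(\mathrm{F}_d)$ holds for some $d$ if and only if, for all large $n$, nefness on the boundary of $\M_{0,n}$ implies nefness. In that case finitely many of the nef cones would determine all the others.

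We prove that $(\mathrm{F}_d)$ is false for every $d$ in every characteristic $p>0$. More precisely, whenever
$$
n\geq \bigl(1600\,p\,(d+3)^4\bigr)^3,
$$
\textit{there is a divisor on $\M_{0,n}$ which is ample on every stratum of dimension at most $d$ and is not nef.} The size of the failure is also unbounded. For fixed $d$, and $n=q^3$ with $q$ a power of $p$, we find a nef divisor $H$ and an effective boundary divisor $E$ such that $H-E$ is nef on all strata of dimension at most $d$, whereas $H-tE$ can be nef only for $t\leq O(n^{-1/3})$. We claim no priority for the failure of $(\mathrm{F}_1)$ itself. To our knowledge, the statements for unbounded $d$ and the unbounded gap are new.

Three ideas come from earlier work. Pixton \cite{Pixton} used a block design to produce a curve class which separates a nef divisor on $\M_{0,12}$ from the cone of boundary divisors. The description of divisors by set functions, and of their boundary expressions by weighted graphs, is the one used by Fedorchuk \cite{Fed1}, \cite{Fed2}. From \cite{Cx} we take the idea of defining the coefficients of a divisor by optimizing, over a collection of ``centers'', a constant corrected by the distance to the center. The centers in this paper are unions of affine planes in $\F_q^3$, from each of which a small proportion of lines has been removed. The value of a center is a convex quadratic function of these proportions, and this choice lets us check all the required inequalities by hand. The paper is organized as follows.

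In Section \ref{sCenters}, we define the centers and the set functions attached to them. We prove that these functions are supermodular, and that deleting a center from a set lowers them by only a small multiple of the deleted measure.

In Section \ref{sDiv}, we review the passage from set functions to divisors on $\M_{0,n}$, together with a standard criterion for nefness.

In Section \ref{sDesigns}, we show that our functions satisfy the inequality attached to any pairwise balanced design on a small number of points.

In Section \ref{sStrata}, we assemble these functions into one divisor, and prove that it is nef on every stratum whose dual tree has only vertices of small valence. Nothing up to this point depends on the characteristic.

In Section \ref{sCurve}, we compute the degree of this divisor on the curve obtained by evaluating all quadratic polynomials over $\F_q$ at a moving point. The results stated above are Theorem \ref{thmMain} and Corollary \ref{corFd}. We also deduce that, for infinitely many $n$, the cone of curves of $\M_{0,n}$ is not generated by curves in the boundary (Corollary \ref{corBoundary}).

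\section{Blocks and centers}\label{sCenters}

This section is purely combinatorial. Its main results are Proposition \ref{propSuper} and Corollary \ref{corCut}.

\subsection{Notation and conventions}
Fix a prime power $q\geq 3$ and an integer $m\geq 4$, and put
$$
\gamma=\frac{1}{20m^2},\qquad \eps=\frac{1}{2m}.
$$
For $t\in\R$ we write $t_+=\max(t,0)$, and for an integer $k\geq 1$ we write $[k]=\{1,\dots,k\}$. Given sets $A_i$ and a set of indices $I$, let $A_I=\bigcup_{i\in I}A_i$.

Let $\Omega=H^0(\p^1_{\F_q},\cO(2))$ be the set of binary quadratic forms over $\F_q$. It has $q^3$ elements. Let $\mu$ be the uniform probability measure on $\Omega$; integrals over subsets of $\Omega$ are taken with respect to $\mu$. The complement of $V\subseteq\Omega$ is denoted by $V^c$, and its indicator function by $\one_V$.

A \textit{block} of \textit{direction} $a\in\p^1(\F_q)$ is a coset of the subspace of forms vanishing at $a$. There are $q(q+1)$ blocks. Two blocks \textit{cross} if their directions differ; distinct blocks which do not cross are disjoint. By interpolation, $r\leq 3$ pairwise crossing blocks meet in a set of measure $q^{-r}$. In particular,
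\begin{equation}\label{eqThree}
\mu(X\cap Y\cap Y')\leq q^{-3}\quad\text{for any three distinct blocks } X,Y,Y'.
\end{equation}
The density of $V$ in a block $X$ is $\mu_X(V)=q\,\mu(V\cap X)$. For a set $\cF$ of blocks, put $\|\cF\|=\#\cF/q$. We call $\cF$ \textit{sparse} if $\|\cF\|\leq 4m$.

\subsection{Definitions and first properties}

\begin{defn}\label{defCenter}
A \textit{piece} on a block $X$ is a pair $(X,T)$, where $T$ is a set of blocks crossing $X$ and $\|T\|<\gamma$. Its \textit{support} and its \textit{value} are
$$
X\bs\bigcup_{Y\in T}Y\qquad\text{and}\qquad \frac{(\gamma-\|T\|)^2}{q}.
$$
Note that the support has density at least $1-\gamma$ in $X$.

Let $\cF$ be a set of blocks. A \textit{center} $\bZ$ over $\cF$ is a possibly empty collection of pieces on distinct blocks of $\cF$. Its support $Z$ is the union of the supports of its pieces, and its value $v(\bZ)$ is the sum of their values. For $V\subseteq\Omega$, define
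$$
g_\cF(V)=\max_{\bZ}\bigl(v(\bZ)-\mu(Z\bs V)\bigr),
$$
where $\bZ$ runs through the centers over $\cF$. A center attaining the maximum is called \textit{optimal} for $V$.
\end{defn}

\begin{lem}\label{lemBasic}
For all $V,W\subseteq\Omega$ the following hold.
\begin{enumerate}
\item $0\leq g_\cF(V)\leq\gamma^2\|\cF\|$. Thus $g_\cF\leq 1/(100m^3)$ if $\cF$ is sparse.
\item $g_\cF(V)\leq g_\cF(W)+\mu(V\bs W)$. Thus $g_\cF$ is non-decreasing.
\item If $\cF_1,\dots,\cF_k$ are disjoint subsets of $\cF$, then $\sum_i g_{\cF_i}(V)\leq g_\cF(V)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), use the empty center and the fact that a piece has value at most $\gamma^2/q$. Part (2) follows from $\mu(Z\bs W)\leq\mu(Z\bs V)+\mu(V\bs W)$. For (3), take the union of optimal centers over the $\cF_i$.
\end{proof}

\begin{prop}\label{propSuper}
The function $g_\cF$ is supermodular, that is,
$$
g_\cF(V_1)+g_\cF(V_2)\leq g_\cF(V_1\cup V_2)+g_\cF(V_1\cap V_2).
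$$
\end{prop}
\begin{proof}
Let $\bZ_1,\bZ_2$ be optimal for $V_1,V_2$. We form two new centers $\bZ_\vee$ and $\bZ_\wedge$. If a block carries a piece of exactly one of $\bZ_1,\bZ_2$, we put that piece in $\bZ_\vee$. If a block $X$ carries pieces $(X,T_1)\in\bZ_1$ and $(X,T_2)\in\bZ_2$, we put $(X,T_1\cap T_2)$ in $\bZ_\vee$, and we put $(X,T_1\cup T_2)$ in $\bZ_\wedge$ provided that $\|T_1\cup T_2\|<\gamma$.

For a block $X$ of the second kind, write
$$
a=\gamma-\|T_1\cap T_2\|,\qquad t_1=\|T_1\bs T_2\|,\qquad t_2=\|T_2\bs T_1\|,
$$
so that $0\leq t_1,t_2<a$. We claim that
\begin{equation}\label{eqConvex}
a^2+(a-t_1-t_2)_+^2\geq (a-t_1)^2+(a-t_2)^2+t_1t_2.
\end{equation}
If $t_1+t_2\leq a$, the left side exceeds the right side by $t_1t_2$. Otherwise the positive numbers $x_i=a-t_i$ satisfy $x_1+x_2<a$, and
$$
a^2-t_1t_2=a(x_1+x_2)-x_1x_2\geq x_1^2+x_2^2.
$$
This proves the claim. Let $\eta$ be the sum of the numbers $t_1t_2/q$ over all blocks of the second kind. By \eqref{eqConvex},
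$$
v(\bZ_\vee)+v(\bZ_\wedge)\geq v(\bZ_1)+v(\bZ_2)+\eta.
$$

Clearly $Z_\wedge\subseteq Z_1\cap Z_2$. A point of $Z_\vee$ outside $Z_1\cup Z_2$ lies in $X\cap Y_1\cap Y_2$ for some block $X$ of the second kind and some $Y_1\in T_1\bs T_2$, $Y_2\in T_2\bs T_1$. By \eqref{eqThree}, these points have total measure at most $\eta$. Finally, comparing indicator functions gives
$$
\mu\bigl((Z_1\cup Z_2)\bs(V_1\cup V_2)\bigr)+\mu\bigl((Z_1\cap Z_2)\bs(V_1\cap V_2)\bigr)\leq\mu(Z_1\bs V_1)+\mu(Z_2\bs V_2).
$$
The proposition follows by using $\bZ_\vee$ for $V_1\cup V_2$ and $\bZ_\wedge$ for $V_1\cap V_2$.
\end{proof}

\begin{lem}\label{lemCut}
Let $\bZ$ be a center over a sparse set $\cF$. Let $W$ be the support of a piece $(Y,T)$, where $Y$ is any block. There is a center $\bZ'$ over $\cF$ such that
$$
Z'\subseteq Z\bs W\qquad\text{and}\qquad v(\bZ')\geq v(\bZ)-\eps\,\mu(Z\cap W).
$$
\end{lem}
\begin{proof}
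Let $(X_1,T_1),\dots,(X_r,T_r)$ be the pieces of $\bZ$ with $X_i\neq Y$ whose supports meet $W$. Then $r\leq 4mq$, each $X_i$ crosses $Y$, and we have $Y\notin T_i$ and $X_i\notin T$. To obtain $\bZ'$, add $Y$ to each $T_i$, discarding the piece if $\|T_i\cup\{Y\}\|\geq\gamma$. If $\bZ$ has a piece on $Y$, discard it too. Then $Z'\subseteq Z\bs W$.

The function $(\gamma-t)_+^2$ is $2\gamma$-Lipschitz for $t\geq 0$, so the first operation lowers the value by at most $2\gamma r/q^2$. Suppose $r\geq 1$, and let $W_i\subseteq Z\cap W$ be the intersection of $W$ with the support of $(X_i,T_i)$. It is obtained from $X_i\cap Y$ by removing fewer than $2\gamma q$ blocks, all different from $X_i$ and $Y$. Hence \eqref{eqThree} gives
$$
(1-2\gamma)q^{-2}\leq\mu(W_i)\leq q^{-2},\qquad \mu(W_i\cap W_j)\leq q^{-3}\quad (i\neq j).
$$
The Cauchy--Schwarz inequality for the function $\sum_i\one_{W_i}$ now yields
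$$
\mu(Z\cap W)\geq\frac{(1-2\gamma)^2r^2q^{-4}}{rq^{-2}+r^2q^{-3}}\geq\frac{(1-2\gamma)^2}{4m+1}\cdot\frac{r}{q^2}.
$$

If $\bZ$ has a piece on $Y$, its value is at most $\gamma^2/q$, and in this case $\mu(Z\cap W)\geq(1-2\gamma)/q$. Altogether,
$$
v(\bZ)-v(\bZ')\leq\left(\frac{2\gamma(4m+1)}{(1-2\gamma)^2}+\frac{\gamma^2}{1-2\gamma}\right)\mu(Z\cap W).
$$
Since $m\geq 4$ and $\gamma\leq 1/320$, the factor in parentheses is at most $10m\gamma=\eps$.
\end{proof}

\begin{cor}\label{corCut}
Let $\cF$ be sparse and let $V\subseteq\Omega$.
\begin{enumerate}
\item If $W$ is the support of a center over any set of blocks, then
$$
g_\cF(V)-g_\cF(V\bs W)\leq\eps\,\mu(V\cap W).
$$
\item If a center over $\cF$ is optimal for $V$ and has a piece on $X$, then
$$
\mu_X(V)\geq 1-\eps-\gamma>\max\left(1-\frac1m,\ \frac56\right).
$$
\item If $\#V\leq 1$, then $g_\cF(V)=0$. For every $V$, we have $g_\cF(V)\leq\mu(V)$.
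\end{enumerate}
\end{cor}
\begin{proof}
Let $\bZ$ be optimal for $V$, and suppose first that $W$ is the support of a single piece. Using the center $\bZ'$ of Lemma \ref{lemCut} for the set $V\bs W$, we get
\begin{equation}\label{eqCut}
0\leq g_\cF(V)-g_\cF(V\bs W)\leq\eps\,\mu(Z\cap W)-\mu\bigl((Z\cap W)\bs V\bigr).
\end{equation}
The right side is at most $\eps\,\mu(V\cap W)$. Part (1) follows by deleting the supports of the pieces one after another.

For (2), take for $W$ the support of the piece of $\bZ$ on $X$. Then \eqref{eqCut} gives $\mu(W\bs V)\leq\eps\,\mu(W)$, so $\mu_X(V)\geq(1-\eps)(1-\gamma)$. By (2), only the empty center can be optimal for a set with at most one element. This and Lemma \ref{lemBasic}(2) imply (3).
\end{proof}

\subsection{Examples}

\begin{example}
Let $X,Y$ be crossing blocks and let $\cF=\{X\}$. Then $g_\cF(X)=\gamma^2/q$. Deleting $X\cap Y$ from $X$ removes measure $q^{-2}$, but lowers $g_\cF$ by at most $2\gamma q^{-2}$. This is much less than Lemma \ref{lemBasic}(2) allows.
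\end{example}

\begin{example}\label{exUntrimmed}
The sets $T$ in Definition \ref{defCenter} are needed. Suppose $\gamma^2q>1$, let $\cF=\{X,Y\}$ consist of two crossing blocks, and let $g^0$ be defined like $g_\cF$ but using only pieces with $T=\emptyset$. Take $x\in X\cap Y$, and put $A_1=X\bs\{x\}$ and $A_2=Y\bs X$. Adding $x$ raises each of $g^0(A_1)$ and $g^0(A_2)$ by $q^{-3}$, while it raises $g^0(A_1\cup A_2)$ by at most $q^{-3}$. Thus $g^0$ violates inequality \eqref{eqF} below, with $A_3=\{x\}$.
\end{example}

\section{Set functions, divisors and weightings}\label{sDiv}

The material of this section is known; see \cite{Knudsen}, \cite{Keel} for the geometry of $\M_{0,n}$, and \cite{Fed1}, \cite{Fed2} for the language of set functions. The ground field is arbitrary.

Let $N$ be a finite set with at least three elements. On $\M_{0,N}$ we have the cotangent classes $\psi_i$, $i\in N$, and the boundary divisors $\Delta_I=\Delta_{N\bs I}$, where $2\leq\#I\leq\#N-2$. A real function $S$ on the subsets of $N$ is \textit{symmetric} if $S(I)=S(N\bs I)$ for all $I$. To such a function we attach the class
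$$
D_S=\sum_{\{I,N\bs I\}}S(I)\Delta_I-\sum_{i\in N}S(\{i\})\psi_i\ \in\ \Pic(\M_{0,N})\otimes\R,
$$
where each boundary divisor occurs once in the first sum.

A \textit{weighting} $w$ on $N$ assigns a real number $w_{ij}=w_{ji}$ to each pair of distinct elements. Put
$$
w(I)=\sum_{\{i,j\}\subseteq I}w_{ij},\qquad \partial w(I)=\sum_{i\in I,\ j\notin I}w_{ij}.
$$
The standard relations $\psi_i+\psi_j=\sum_{i\in I,\,j\notin I}\Delta_I$ say that $D_{\partial w}=0$. We call $w$ \textit{tight} for $S$ if $\partial w(I)\leq S(I)$ for every non-empty proper subset $I$, with equality when $\#I=1$. In that case $D_S=D_{S-\partial w}$ is a non-negative combination of boundary divisors.

Partitions are understood to have non-empty parts. If $\cP$ is a partition of $N$, then $S$ induces a symmetric function $S_\cP$ on the subsets of $\cP$, by taking unions. Each vertex $\nu$ of the dual tree of a stratum determines a partition $\cP_\nu$ of $N$, with one part for each edge or marking at $\nu$. The stratum is isomorphic to $\prod_\nu\M_{0,\cP_\nu}$. The conormal bundle of a boundary divisor is the tensor product of the two cotangent lines at the node, and consequently the restriction of $D_S$ to the stratum is
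\begin{equation}\label{eqRestrict}
\sum_\nu\mathrm{pr}_\nu^\ast D_{S_{\cP_\nu}}.
\end{equation}
We define the \textit{valence} of the stratum to be $\max_\nu\#\cP_\nu$. Its dimension is $\sum_\nu(\#\cP_\nu-3)$, so a stratum of dimension $d$ has valence at most $d+3$.

\begin{lem}\label{lemCriterion}
Suppose that $S_\cP$ has a tight weighting for every partition $\cP$ of $N$ with $3\leq\#\cP\leq m$. Then $D_{S_\cP}$ is nef for all such $\cP$, and $D_S$ is nef on every stratum of valence at most $m$.
\end{lem}
\begin{proof}
We use induction on $\#\cP$. If $\#\cP=3$, then $\M_{0,\cP}$ is a point. In general, $D_{S_\cP}$ is a non-negative combination of boundary divisors, so it has non-negative degree on every irreducible curve not contained in the boundary. By \eqref{eqRestrict}, its restriction to a boundary divisor is a sum of pull-backs of two classes of the same kind, attached to partitions of $N$ with fewer parts. These are nef by induction. The second assertion follows from the first and \eqref{eqRestrict}.
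\end{proof}

\begin{lem}\label{lemStar}
Let $\rho_i\geq 0$ for $i\in N$, and put $\rho(I)=\sum_{i\in I}\rho_i$. The function $I\mapsto\min(\rho(I),\rho(N\bs I))$ has a tight weighting.
\end{lem}
\begin{proof}
If $\rho_i\geq\rho(N\bs\{i\})$ for some $i$, put $w_{ij}=\rho_j$ for $j\neq i$, and give all other pairs weight zero. Otherwise, divide a circle into arcs of lengths $\rho_i$, each shorter than a half-circle, and let $w_{ij}$ be the length of the set of points of the $i$th arc whose antipode lies in the $j$th arc. In both cases $w\geq 0$ and $\partial w(\{i\})=\min(\rho_i,\rho(N\bs\{i\}))$ for all $i$. Hence $\partial w(I)\leq\rho(I)$ for every $I$, and we can apply this also to $N\bs I$.
\end{proof}

\begin{example}\label{exH}
Take $N=\Omega$ and $S_0(V)=\min(\mu(V),\mu(V^c))$. The two lemmas show that $H:=D_{S_0}$ is nef. Up to a positive factor, $H$ is the pull-back of the polarization of the GIT quotient of $(\p^1)^\Omega$ by $\mathrm{SL}_2$ with equal weights; cf.\ \cite{AS}.
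\end{example}

\section{Balanced designs}\label{sDesigns}

Throughout this section, $\cF$ is a sparse set of blocks and $g=g_\cF$. We first extend $g$ from sets to functions. For $\phi:\Omega\to\R_{\geq 0}$, put
$$
\hat g(\phi)=\int_0^\infty g(\{\phi>h\})\,dh.
$$
This is non-decreasing in $\phi$, and
\begin{equation}\label{eqSplit}
\hat g(\phi)=\hat g(\min(\phi,1))+\hat g((\phi-1)_+).
\end{equation}
The extension of a supermodular function vanishing on the empty set is concave and positively homogeneous \cite[\S4]{Lovasz}. By Proposition \ref{propSuper} and Corollary \ref{corCut}(3), we therefore have
\begin{equation}\label{eqLovasz}
\sum_jc_j\,g(V_j)\leq\hat g\Bigl(\sum_jc_j\one_{V_j}\Bigr)\qquad\text{whenever all } c_j\geq 0.
\end{equation}

\begin{lem}\label{lemExt}
Let $\phi:\Omega\to\R_{\geq 0}$.
\begin{enumerate}
\item If $\phi\leq r$ for a constant $r$, then $\hat g(\phi)\leq r\,g(V)+\int_{V^c}\phi$ for all $V\subseteq\Omega$.
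\item If $\phi'=(\phi-\sum_jc_j\one_{W_j})_+$, where $c_j\geq 0$ and each $W_j$ is the support of a center over some set of blocks, then
$$
\hat g(\phi)\leq\hat g(\phi')+\eps\int_\Omega(\phi-\phi').
$$
\end{enumerate}
\end{lem}
\begin{proof}
Write $V_h=\{\phi>h\}$. For (1), integrate the inequality $g(V_h)\leq g(V)+\mu(V_h\bs V)$ over $0\leq h\leq r$.

In (2) we may subtract the terms one at a time, so assume $\phi'=(\phi-c\one_W)_+$. Put $\ell(h)=g(V_h)-g(V_h\bs W)$. For $h\geq 0$, the set $\{\phi'>h\}$ is the union of $V_{h+c}$ and $V_h\bs W$, and these two sets intersect in $V_{h+c}\bs W$. Supermodularity gives
$$
g(\{\phi'>h\})\geq g(V_h)-\ell(h)+\ell(h+c).
$$
Integrating and applying Corollary \ref{corCut}(1), we obtain
$$
\hat g(\phi)-\hat g(\phi')\leq\int_0^c\ell(h)\,dh\leq\eps\int_W\min(\phi,c)=\eps\int_\Omega(\phi-\phi').
$$
\end{proof}

\begin{defn}
A \textit{balanced design} on $[k]$, $k\geq 2$, is a family of real numbers $c_I\geq 0$, indexed by the subsets $I\subseteq[k]$ with $\#I\geq 2$, such that $\sum_{I\ni i,j}c_I=1$ for all $i\neq j$. We put $r_i=\sum_{I\ni i}c_I$, so that $r_i\geq 1$.
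\end{defn}

\begin{thm}\label{thmDesign}
Let $A_1,\dots,A_k$ be disjoint subsets of $\Omega$, where $2\leq k\leq m-1$. For every balanced design on $[k]$,
\begin{equation}\label{eqDesign}
\sum_Ic_I\,g(A_I)\leq g(A_{[k]})+\sum_{i=1}^k(r_i-1)\,g(A_i).
\end{equation}
\end{thm}
\begin{proof}
Let $A_0=\Omega\bs A_{[k]}$. Since $k+1\leq m$, we can write $\cF$ as a disjoint union of sets $\cF_0,\dots,\cF_k$ such that $\mu_X(A_i)\geq 1/m$ for $X\in\cF_i$. These sets are sparse, so the results above apply to $g_i:=g_{\cF_i}$.

For each $I$, choose a center $\bZ_I$ over $\cF$ which is optimal for $A_I$. Define functions on $\Omega$ by
$$
s=\sum_Ic_I\one_{Z_I},\qquad s_i=\sum_{I\ni i}c_I\one_{Z_I},\qquad b_i=\sum_{I\not\ni i}c_I\one_{Z_I}\qquad(i\in[k]),
$$
and put $u=\min(s,1)$ and $b_0=(s-1)_+$. Then
\begin{equation}\label{eqLHS}
\sum_Ic_I\,g(A_I)=\sum_Ic_I\,v(\bZ_I)-\int_{A_0}u-\sum_{j=0}^k\int_{A_j}b_j.
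\end{equation}

By Corollary \ref{corCut}(2), a block of $\cF_i$ can carry a piece of $\bZ_I$ only if $i\in I$. Sorting the pieces according to $i$ gives $v(\bZ_I)\leq\sum_{i\in I}g_i(Z_I)$. Hence, by \eqref{eqLovasz},
$$
\sum_Ic_I\,v(\bZ_I)\leq\sum_{i=1}^k\hat g_i(s_i).
$$
For $i\in[k]$, write $(s_i-1)_+=y_i+e_i$, where
$$
y_i=(s_i-1-b_i)_+,\qquad e_i=\min\bigl((s_i-1)_+,\,b_i\bigr).
$$
From \eqref{eqSplit} and Lemma \ref{lemExt}(2) we get
$$
\hat g_i(s_i)\leq\hat g_i(u)+\hat g_i(y_i)+\eps\int_\Omega e_i.
$$
Since $u\leq 1$ and $y_i\leq r_i-1$, Lemmas \ref{lemBasic}(3) and \ref{lemExt}(1) give
\begin{align*}
\sum_{i=1}^k\hat g_i(u)&\leq\hat g(u)\leq g(A_{[k]})+\int_{A_0}u,\\
\hat g_i(y_i)&\leq\hat g(y_i)\leq(r_i-1)\,g(A_i)+\int_{A_i^c}y_i.
\end{align*}
After substituting these estimates into \eqref{eqLHS}, we see that it suffices to prove the pointwise inequalities
\begin{equation}\label{eqPointwise}
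\sum_{i\in[k]\bs\{j\}}y_i+\eps\sum_{i=1}^ke_i\leq b_j\qquad(0\leq j\leq k).
\end{equation}

Fix a point of $\Omega$, and put $b=\min(b_0,\dots,b_k)$. We have
\begin{equation}\label{eqPair}
(s_i-1)_+\leq b_j\qquad\text{for } i\in[k]\text{ and } j\neq i.
\end{equation}
For $j=0$ this holds because $s_i\leq s$. For $j\geq 1$ it holds because the sets $I$ containing both $i$ and $j$ have total weight $1$. As also $e_i\leq b_i$, we conclude that $e_i\leq b$ for every $i$, and so $\eps\sum_ie_i\leq b$. This proves \eqref{eqPointwise} when its first sum vanishes.

Suppose instead that $y_l>0$ for some $l\in[k]\bs\{j\}$. Then $e_l=b_l\geq b$. For $i\in[k]\bs\{l\}$, two applications of \eqref{eqPair} give
$$
(s_i-1)_+\leq b_l<s_l-1\leq b_i,
$$
so $y_i=0$. The left side of \eqref{eqPointwise} is therefore at most $y_l+e_l=s_l-1$, which is at most $b_j$ by \eqref{eqPair}.
\end{proof}

\begin{cor}\label{corDual}
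For $A_1,\dots,A_k$ as in Theorem \ref{thmDesign}, there is a non-negative weighting $w$ on $[k]$ such that
$$
g(A_I)\leq\sum_{i\in I}g(A_i)+w(I)\qquad\text{for all } I\subseteq[k],
$$
with equality for $I=[k]$.
\end{cor}
\begin{proof}
Put $\delta_I=g(A_I)-\sum_{i\in I}g(A_i)$; this vanishes for $\#I\leq 1$. Minimize $w([k])$ over all weightings satisfying $w(I)\geq\delta_I$ for $\#I\geq 2$. This linear program is feasible, and its objective is bounded below by $\delta_{[k]}$. By duality, its minimum is the maximum of $\sum_Ic_I\delta_I$ over all balanced designs, which is at most $\delta_{[k]}$ by \eqref{eqDesign}. So a minimizer has $w([k])=\delta_{[k]}$. Finally, $w_{ij}\geq\delta_{\{i,j\}}\geq 0$ by supermodularity.
\end{proof}

\begin{rem}
For the design formed by the three pairs in $[3]$, inequality \eqref{eqDesign} reads
\begin{equation}\label{eqF}
\sum_{i<j}g(A_i\cup A_j)\leq g(A_1\cup A_2\cup A_3)+\sum_ig(A_i).
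\end{equation}
This is the inequality imposed by an F-curve. Up to sign, it is also the ``monogamy'' inequality for minimal cuts \cite{HHM}. The reduction of \eqref{eqDesign} to a pointwise inequality is in the spirit of the proofs by contraction in \cite{Bao}.
\end{rem}

\section{Small strata}\label{sStrata}

A sparse set contains at most $4mq$ of the $q(q+1)$ blocks, whereas the divisor we need must involve all of them. We therefore put
$$
g_\ast(V)=\max_{\cF\text{ sparse}}g_\cF(V),
$$
and define symmetric functions on the subsets of $\Omega$ by
\begin{align*}
S(V)&=\min\bigl(4\mu(V)-2g_\ast(V),\ 4\mu(V^c)-2g_\ast(V^c)\bigr),\\
S^\cF(V)&=\min\bigl(4\mu(V)-2g_\cF(V),\ 4\mu(V^c)-2g_\cF(V^c)\bigr),
\end{align*}
where $\cF$ is sparse. By Lemma \ref{lemBasic}(1), if $\mu(V)<5/12$, then both minima are attained by the first term. The next lemma shows that one sparse set accounts for all the values of $S$ on a given small partition.

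\begin{lem}\label{lemLocal}
Let $\cP=\{A_0,\dots,A_k\}$ be a partition of $\Omega$ with at most $m$ parts. There is a sparse set $\cF$ such that $S(A_I)=S^\cF(A_I)$ for all $I\subseteq\{0,\dots,k\}$.
\end{lem}
\begin{proof}
Let $\cF$ consist of the blocks $X$ for which there is some $I$ with
$$
\mu(A_I)\leq\frac{7}{12}\qquad\text{and}\qquad\mu_X(A_I)\geq\frac56.
$$
We first check that $\cF$ is sparse. For each direction, consider the space of functions of mean zero on $\Omega$ which are constant on the blocks of that direction. These spaces are mutually orthogonal, since crossing blocks meet in measure $q^{-2}$. Bessel's inequality for $\one_{A_i}$ gives
$$
\frac1q\sum_X\bigl(\mu_X(A_i)-\mu(A_i)\bigr)^2\leq\mu(A_i),
$$
where $X$ runs through all blocks. If $X\in\cF$, then $\sum_i|\mu_X(A_i)-\mu(A_i)|\geq 1/2$, so by the Cauchy--Schwarz inequality
$$
\sum_{i=0}^k\frac{\bigl(\mu_X(A_i)-\mu(A_i)\bigr)^2}{\mu(A_i)}\geq\frac14.
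$$
Comparing the two displays, we find $\|\cF\|\leq 4(k+1)\leq 4m$.

It follows that $g_\cF\leq g_\ast$. If $\mu(A_I)\leq 7/12$, then by Corollary \ref{corCut}(2) a center realizing $g_\ast(A_I)$ is a center over $\cF$, so $g_\ast(A_I)=g_\cF(A_I)$. A set of measure greater than $7/12$ does not affect the minima defining $S$ and $S^\cF$. This proves the lemma.
\end{proof}

\begin{thm}\label{thmStrata}
For every partition $\cP$ of $\Omega$ with $3\leq\#\cP\leq m$, the function $S_\cP$ has a tight weighting. Consequently, over any field, $D_S$ is nef on every stratum of $\M_{0,\Omega}$ of valence at most $m$.
\end{thm}
\begin{proof}
Choose $\cF$ as in Lemma \ref{lemLocal}, and put $g=g_\cF$ and $f=4\mu-2g$. Index the parts of $\cP$ by $N=\{0,\dots,k\}$ in such a way that $f(A_0)\geq f(A_i)$ for all $i$. Since $g\leq\mu$, we have $\sum_if(A_i)\geq 2$, and so $f(A_0)\geq 2/m$.

Take the weighting $w$ on $[k]$ given by Corollary \ref{corDual}, and extend it to $N$ by
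$$
w_{0j}=\min\bigl(\mu(A_j),\,g(\Omega)\bigr).
$$
Put $G(I)=\sum_{i\in I}g(A_i)+w(I)$. We claim that $g(A_I)\leq G(I)$ for all $I\subseteq N$. This is known if $0\notin I$. If $I=J\cup\{0\}$ with $J\subseteq[k]$, then $G(J)\geq 0$, and Lemma \ref{lemBasic} gives
$$
g(A_I)\leq g(A_0)+\min\bigl(\mu(A_J),\,g(\Omega)\bigr)\leq g(A_0)+\sum_{j\in J}w_{0j}\leq G(I).
$$

Now let $\rho_i=f(A_i)-\partial w(\{i\})$ and $\rho(I)=\sum_{i\in I}\rho_i$. Then
\begin{equation}\label{eqResidual}
\rho(I)+\partial w(I)=4\mu(A_I)-2G(I)\leq f(A_I),
\end{equation}
with equality if $\#I=1$ or $I=[k]$. We need two facts about the numbers $\rho_i$.

First, they are non-negative. Indeed, $\rho_0\geq 2/m-m\,g(\Omega)>0$ by Lemma \ref{lemBasic}(1). For $i\in[k]$ we have
$$
G([k])-G([k]\bs\{i\})\leq g(A_{[k]})-g(A_{[k]\bs\{i\}})\leq\mu(A_i),
$$
and therefore
$$
\rho_i=4\mu(A_i)-g(A_i)-w_{0i}-\bigl(G([k])-G([k]\bs\{i\})\bigr)\geq\mu(A_i).
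$$

Second, $\rho_i\leq\rho(N\bs\{i\})$ for $i\in[k]$. Indeed, since $w\geq 0$ and $w_{0j}\leq\mu(A_j)\leq\rho_j$,
$$
\rho_i-\rho_0=f(A_i)-f(A_0)+\sum_{j\neq 0,i}(w_{0j}-w_{ij})\leq\sum_{j\neq 0,i}\rho_j.
$$

Let $w'$ be the weighting attached to the $\rho_i$ by Lemma \ref{lemStar}. Applying \eqref{eqResidual} to $I$ and to $N\bs I$, we get
$$
\partial(w+w')(I)\leq\min\bigl(f(A_I),\,f(A_{N\bs I})\bigr)=S(A_I).
$$
If $I=\{i\}$ with $i\in[k]$, then by the second fact the left side is $\partial w(\{i\})+\rho_i=f(A_i)$, so equality holds. If $I=\{0\}$, equality holds because \eqref{eqResidual} is an equality for both $\{0\}$ and $[k]$. Thus $w+w'$ is tight for $S_\cP$. The last assertion follows from Lemma \ref{lemCriterion}.
\end{proof}

\section{The curve of quadratic forms}\label{sCurve}

From now on $K$ is algebraically closed of characteristic $p>0$, and $q$ is a power of $p$. Let $\Sigma\to\p^1_K$ be the ruled surface obtained by adding a section at infinity to the total space of $\cO(2)$. Each $x\in\Omega$ defines a section of $\Sigma$ with self-intersection $2$. These sections are distinct, so they give a morphism
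$$
\varphi:\p^1_K\longrightarrow\M_{0,\Omega}
$$
whose image is not contained in the boundary. Recall the nef class $H=D_{S_0}$ of Example \ref{exH}.

\begin{lem}\label{lemCurve}
We have $\deg\varphi^\ast H=2$, and $\deg\varphi^\ast\Delta_X\geq 1$ for every block $X$.
\end{lem}
\begin{proof}
For $a\in\p^1(K)$ and $l\geq 0$, let $\Omega_{a,l}=\{x\in\Omega\mid\ord_a(x)\geq l\}$. The dimensions over $\F_q$ of $\Omega_{a,0},\Omega_{a,1},\dots$ are $3,2,1,0$ if $a$ is rational over $\F_q$. They are $3,1,0$ if $a$ is quadratic over $\F_q$, and $3,0$ otherwise.

Call $(a,l,V)$ a \textit{cluster} if $l\geq 1$, $\Omega_{a,l}\neq 0$, and $V$ is a coset of $\Omega_{a,l}$. For every cluster with $l=1$, blow up the point of $\Sigma$ over $a$ through which the sections in $V$ pass. Then, for every cluster with $l=2$, blow up the point over $a$ through which their strict transforms pass. All these points are smooth points of their fibres, since they lie on sections. We obtain a smooth surface with reduced nodal fibres and disjoint sections. By the list of dimensions, every component of a fibre has at least $q\geq 3$ special points. So this is the stable family corresponding to $\varphi$.

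The nodes of the fibres correspond to the clusters, and the node of $(a,l,V)$ separates the markings in $V$ from those in $V^c$. As the surface is smooth, this node contributes $1$ to $\deg\varphi^\ast\Delta_V$. Every block occurs in a cluster, which proves the second assertion.

If $x$ lies in $r_x$ clusters, then its section now has self-intersection $2-r_x$, so $\deg\varphi^\ast\psi_x=r_x-2$. Every cluster satisfies $\mu(V)\leq 1/q$, and hence $S_0(V)=\mu(V)$. Therefore
$$
\deg\varphi^\ast H=\sum_{(a,l,V)}\mu(V)-\frac{1}{q^3}\sum_{x\in\Omega}(r_x-2)=2.
$$
\end{proof}

\begin{thm}\label{thmMain}
Let $q\geq 3$ be a power of $p$, let $n=q^3$, and let $m\geq 4$. There is a non-negative rational combination $E$ of boundary divisors of $\M_{0,n}$ with the following properties over $K$.
\begin{enumerate}
\item $H-E$ is nef on every stratum of valence at most $m$, and in particular on every stratum of dimension at most $m-3$.
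\item $H-tE$ is not nef for any $t>1600\,m^4/(q+1)$.
\end{enumerate}
In particular, $H-E$ is not nef if $q\geq 1600\,m^4$.
\end{thm}
\begin{proof}
Let $S$ be the function of Section \ref{sStrata}, and put $e=S_0-S/4$ and $E=D_e$. The function $e$ takes non-negative rational values, and $e(V)=g_\ast(V)/2$ if $\mu(V)<5/12$. By Corollary \ref{corCut}(3), it vanishes on singletons. Hence $E=\sum e(V)\Delta_V$ is a non-negative combination of boundary divisors. Since $H-E=D_S/4$, part (1) is Theorem \ref{thmStrata}.

For a block $X$, the center consisting of the piece $(X,\emptyset)$ shows that $e(X)\geq\gamma^2/(2q)$. The $q(q+1)$ blocks give distinct boundary divisors, and every boundary divisor has non-negative degree on $\varphi$. By Lemma \ref{lemCurve},
$$
\deg\varphi^\ast E\geq q(q+1)\frac{\gamma^2}{2q}=\frac{q+1}{800\,m^4}.
$$
Together with $\deg\varphi^\ast H=2$, this proves (2).
\end{proof}

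\begin{cor}\label{corFd}
Let $d\geq 1$ and $n\geq\bigl(1600\,p\,(d+3)^4\bigr)^3$. Over $K$, there is a divisor on $\M_{0,n}$ which is ample on every stratum of dimension at most $d$ and is not nef. Thus $(\mathrm{F}_d)$ is false for all $d$.
\end{cor}
\begin{proof}
Put $m=d+3$, and let $q$ be the least power of $p$ with $q\geq 1600\,m^4$. Then $q^3\leq n$. The forgetful map $\pi:\M_{0,n}\to\M_{0,q^3}$ is surjective, and it maps each stratum onto a stratum. By Theorem \ref{thmMain}, $\pi^\ast(H-E)$ is nef on all strata of dimension at most $d$, and is not nef. Since the nef cone is closed, it remains non-nef after we add a sufficiently small ample $\Q$-divisor. A multiple of the sum is the required divisor.
\end{proof}

\begin{cor}\label{corBoundary}
For every $m\geq 4$ there is an integer $n$ with
$$
m<n\leq(1600\,p\,m^4)^3
$$
such that some divisor on $\M_{0,n}$ over $K$ is ample on every boundary divisor and is not nef. In particular, for infinitely many $n$ the closed cone of curves of $\M_{0,n}$ is strictly larger than the closed cone generated by the curves in the boundary.
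\end{cor}
\begin{proof}
Again let $q$ be the least power of $p$ with $q\geq 1600\,m^4$, so that $D_S$ is not nef. Among the partitions $\cP$ of $\Omega$ for which $D_{S_\cP}$ is not nef, choose one with the least number $n$ of parts. Then $n\leq q^3$, and $n>m$ by Theorem \ref{thmStrata} and Lemma \ref{lemCriterion}. By \eqref{eqRestrict} and the minimality of $n$, the class $D_{S_\cP}$ is nef on every boundary divisor of $\M_{0,\cP}$. Now add a small ample $\Q$-divisor and clear denominators.
\end{proof}

\begin{rem}
We have not tried to optimize the constants or the exponents. The characteristic of $K$ enters only through the existence of $\varphi$. The class $H-E$ makes sense over every field, and part (1) of Theorem \ref{thmMain} holds over every field. We do not know whether this class is nef in characteristic zero, and our argument does not decide any of the statements $(\mathrm{F}_d)$ there.
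\end{rem}

\end{document}
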